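\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=magenta,linkcolor=blue]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\HH}{\mathbb H}
\newcommand{\Sp}{\mathbb S}
\newcommand{\BB}{\mathbb B}
\newcommand{\E}{\mathrm e}
\newcommand{\e}{\mathbf e}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[The sharp Michael--Simon inequality]{Horospherical support functions and the sharp Michael--Simon inequality in hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we use the correspondence between horospherical support functions and conformal metrics on the sphere to prove Sobolev inequalities on submanifolds of hyperbolic space. In the first part, we show that the Michael--Simon inequality holds with the sharp Euclidean constant in codimension at most two, with an additional Poincar\'e term in dimension $n\geq4$. In particular, minimal submanifolds of codimension at most two satisfy the Euclidean isoperimetric inequality, and they satisfy the hyperbolic one up to the factor $1-5/n$. For minimal surfaces in $\HH^3$ of area at most $2\pi(\sqrt2-1)$ we obtain the exact hyperbolic isoperimetric inequality.

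In the second part, we treat closed submanifolds, and prove a sharp logarithmic Sobolev inequality in codimension less than $n$ and a sharp Willmore type inequality for hypersurfaces. None of the results requires convexity, embeddedness or a restriction on the genus or the number of boundary components.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $X:\Sigma^n\to\HH^{n+m}$, $n\geq2$, be a smooth immersion of a compact manifold, possibly with boundary, into the hyperbolic space of curvature $-1$. We write $\II$ for its second fundamental form and $H=\tr\II$ for its mean curvature vector. We are interested in the largest constant $C$ for which the Michael--Simon inequality
\begin{equation}\label{eq:MS}
\int_\Sigma\bigl(|\nabla f|+f|H|\bigr)\,d\mu\geq C\left(\int_\Sigma f^{\frac n{n-1}}\,d\mu\right)^{\frac{n-1}n}
\end{equation}
holds for all such immersions and all smooth $f\geq0$ supported in the interior of $\Sigma$. Small totally geodesic balls show that $C\leq n|\BB^n|^{1/n}$, where $\BB^n$ is the Euclidean unit ball.

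In Euclidean space, \eqref{eq:MS} goes back to Allard \cite{Al} and Michael and Simon \cite{MS}. Hoffman and Spruck \cite{HS} extended it in 1974 to a class of Riemannian manifolds which includes $\HH^{n+m}$. The constants in these papers are not optimal. Brendle \cite{Br1} obtained $C=n|\BB^n|^{1/n}$ in Euclidean space for $m\leq2$, and with it the sharp isoperimetric inequality for minimal submanifolds. His proof develops the Alexandrov--Bakelman--Pucci (ABP) argument used by Cabr\'e \cite{Ca} for domains. It has since been extended to manifolds of nonnegative sectional curvature \cite{Br3} and applied to a number of related inequalities, see e.g. \cite{Br2,Ph,WY}. The sign of the curvature matters here, because the Jacobian comparison for the exponential map is reversed when the curvature is negative.

In hyperbolic space, minimal submanifolds satisfy the linear inequality $|\partial\Sigma|\geq(n-1)|\Sigma|$, see \cite{Ya,CG2}, and they are expected to satisfy the isoperimetric inequality of $\HH^n$. Choe and Gulliver \cite{CG1} proved this for surfaces with radially connected boundary, in particular for those with at most two boundary components. Schulze \cite{Sc} proved optimal inequalities for three-dimensional area minimizers. For general submanifolds, to our knowledge, the best constant in \eqref{eq:MS} has not been determined, even for surfaces in $\HH^3$.

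Our starting point is an idea from the work of Andrews, Chen and Wei \cite[\S\S5, 7]{ACW} on curvature flows, which is closely related to earlier work of Epstein \cite{Ep} and of Espinar, G\'alvez and Mira \cite{EGM}. A horospherically convex hypersurface is parametrized by its horospherical Gauss map. Its horospherical support function then defines a conformal metric on the sphere, and the Schouten tensor of this metric has eigenvalues $\frac12+\frac1{\kappa_i-1}$. We carry this construction over to a pair consisting of an arbitrary submanifold and a function on it. This leads to the following results:
\begin{itemize}
\item[(1)] The best constant in \eqref{eq:MS} is $n|\BB^n|^{1/n}$ for all $n\geq2$ and $m\leq2$.
\item[(2)] The inequality improves on the Euclidean one by a term reflecting the negative curvature, when $n\geq4$ and for surfaces in $\HH^3$.
\item[(3)] Closed submanifolds satisfy sharp logarithmic Sobolev and Willmore type inequalities in the ranges of codimension given below.
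\end{itemize}

\subsection{The sharp Michael--Simon inequality}
For a positive smooth function $f$ on $\Sigma$, set
\[
\Lambda(f)=\int_\Sigma\sqrt{|\nabla f|^2+f^2|H|^2}\,d\mu+\int_{\partial\Sigma}f .
\]
Since $\HH^{n+1}$ is totally geodesic in $\HH^{n+2}$, the statements in codimension two include hypersurfaces.

\begin{thm}\label{thm1}
Let $n\geq3$, and let $X:\Sigma^n\to\HH^{n+2}$ be a smooth immersion of a compact manifold, possibly with boundary. Then every positive smooth function $f$ on $\Sigma$ satisfies
\begin{equation}\label{eq:main}
\Lambda(f)^2\geq n^2|\BB^n|^{\frac2n}\left(\int_\Sigma f^{\frac n{n-1}}d\mu\right)^{\frac{2(n-1)}n}+c_n^2\left(\int_\Sigma f\,d\mu\right)^2,
\end{equation}
where $c_n=\frac{(n-1)(n-3)}{n+1}$.
\end{thm}

The coefficient of the first term is optimal. Large totally geodesic balls show that $c_n$ cannot be replaced by any number greater than $n-1$.

Let $I_n(V)$ denote the boundary area of a geodesic ball of volume $V$ in $\HH^n$.

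\begin{cor}\label{cor1}
If $\Sigma^n$, $n\geq3$, is a compact minimal submanifold immersed in $\HH^{n+2}$, then
\[
|\partial\Sigma|\geq n|\BB^n|^{\frac1n}|\Sigma|^{\frac{n-1}n}
\quad\text{and}\quad
|\partial\Sigma|\geq\frac{c_n}n\,I_n(|\Sigma|)\geq\Bigl(1-\frac5n\Bigr)I_n(|\Sigma|).
\]
\end{cor}

The main step is Proposition \ref{prop:key}. Given a negative function $u$ on $\Sigma$, we consider the union of the balls of radius $-u(x)$ centred at $X(x)$, and its support function with respect to horo-balls touching it from outside. In the usual ABP argument one would use only the surjectivity of the associated Gauss map. That leaves an error term of the wrong sign, since horospheres are curved. We apply the sharp Sobolev inequality on the sphere to the associated conformal metric instead. The scalar curvature of this metric contributes a factor less than one. An algebraic inequality (Lemma \ref{lem:alg}) shows that this factor cancels the error, and that it leaves the term $c_n$ to spare. We then take $u$ to solve a Neumann problem modelled on the one in \cite{Br1}.

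\subsection{Surfaces}
For surfaces in $\HH^4$ the algebraic inequality is not available. We replace it by an estimate whose error has mean zero as a function of $|\nabla u|^2$, and control the distribution of $|\nabla u|$ by using all the functions $u/s$, $0<s\leq1$.

\begin{thm}\label{thm2}
Let $\Sigma$ be a compact surface, possibly with boundary, immersed in $\HH^{2+m}$. Write $A=|\Sigma|$ and $L=|\partial\Sigma|+\int_\Sigma|H|\,d\mu$.
\begin{itemize}
\item[(i)] If $m\leq2$, then $L^2\geq4\pi A$.
\item[(ii)] If $m=1$, then $L^2\geq4\pi A+A\min\{A,A_*\}$, where $A_*=2\pi(\sqrt2-1)$.
\end{itemize}
\end{thm}

By the co-area formula, (i) implies \eqref{eq:MS} with $C=2\sqrt\pi$. Together with Theorem \ref{thm1}, this gives result (1) above. Equality holds in (ii) for totally geodesic round discs of area at most $A_*$.

\begin{rem}
We obtain the exact comparison $|\partial\Sigma|\geq I_n(|\Sigma|)$ only for minimal surfaces in $\HH^3$ with $|\Sigma|\leq A_*$. As in \cite{Br1}, we do not determine the best constant in \eqref{eq:MS} for $m\geq3$.
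\end{rem}

\subsection{Closed submanifolds}
Proposition \ref{prop:key} has two further consequences.

\begin{thm}\label{thm3}
Let $\Sigma^n$, $n\geq2$, be a closed connected manifold immersed in $\HH^{n+m}$.
\begin{itemize}
\item[(i)] If $1\leq m\leq n-1$, then every positive smooth $f$ with $\int_\Sigma f\,d\mu=1$ satisfies
\[
\int_\Sigma f\log f\,d\mu+n+\frac n2\log(4\pi)\leq\int_\Sigma\Bigl(\frac{|\nabla f|^2}f+f|H|^2\Bigr)d\mu .
\]
\item[(ii)] If $m=1$, then
\[
\int_\Sigma\Bigl(\frac{|H|^2}{n^2}-1\Bigr)_+^{n/2}d\mu\geq|\Sp^n| .
\]
\end{itemize}
\end{thm}

Part (i) is the hyperbolic version of Brendle's inequality \cite{Br2}. Its constant is optimal, as one sees from Gaussians concentrating at a point. In (ii) equality holds for geodesic spheres. The case $n=2$ of (ii) is classical. In higher dimensions, Hu \cite{Hu} proved a Willmore type inequality for star-shaped mean convex hypersurfaces by inverse mean curvature flow. Sharp Sobolev inequalities on the sphere have been used before to evaluate the limits of such flows, see \cite{BHW,LWX}. Here they are applied to the support function directly, which is why no assumption on the shape of $\Sigma$ is needed.

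\section{Preliminaries}
Throughout the paper $m\geq1$ and $N=n+m-1\geq2$. We write $\bar\nabla$, $\nabla$ and $D$ for the connections of $\HH^{N+1}$, $\Sigma$ and the unit sphere $\Sp^N$. The outward unit conormal of $\partial\Sigma$ is $\eta$. Symmetric bilinear forms are identified with endomorphisms.

\subsection{Busemann functions}
We regard $\HH^{N+1}$ as the upper unit hyperboloid in Minkowski space $\mathbb R^{N+1,1}$. For $\e\in\Sp^N$ and $X\in\HH^{N+1}$, put
\[
\varphi(X,\e)=-X\cdot(\e,1),\qquad b(X,\e)=\log\varphi(X,\e).
\]
The level sets of $b(\cdot,\e)$ are the horospheres centred at $\e$. The unit vector at $X$ which points towards $\e$ is
\[
\xi(X,\e)=-\bar\nabla b=\varphi^{-1}(\e,1)-X .
\]
Since $\bar\nabla^2\varphi=\varphi\,\mathrm I$, we have
\begin{equation}\label{eq:hessb}
\bar\nabla^2b=\mathrm I-\xi\otimes\xi .
\end{equation}
For fixed $X$, the map $\e\mapsto\xi(X,\e)$ is a diffeomorphism onto the unit sphere of $T_X\HH^{N+1}$. As $(\e,1)$ is a null vector, this map is conformal:
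\begin{equation}\label{eq:conf}
|D_w\xi|=\varphi^{-1}|w|,\qquad w\in T_\e\Sp^N .
\end{equation}

By \eqref{eq:hessb}, the restriction of $b(\cdot,\e)$ to $\Sigma$ satisfies
\[
\dv(f\nabla b)=f(n-|\nabla b|^2)+\langle\nabla f+fH,\bar\nabla b\rangle .
\]
Integrating gives the well-known linear inequality
\begin{equation}\label{eq:linear}
\Lambda(f)\geq(n-1)\int_\Sigma f\,d\mu .
\end{equation}

\subsection{Conformal metrics on the sphere}
For a function $v$ on $\Sp^N$, define
\[
\mathcal S[v]=1+\frac2N\Delta_{\Sp^N}v-\frac{N-2}N|Dv|^2 .
\]
The metric $\E^{-2v}g_{\Sp^N}$ has scalar curvature $N(N-1)\E^{2v}\mathcal S[v]$. If $X_0$ is the time coordinate of $X$, then $\Delta_{\Sp^N}\varphi=N(X_0-\varphi)$ and $|D\varphi|^2=2X_0\varphi-\varphi^2-1$. Hence
\begin{equation}\label{eq:round}
\mathcal S[b(X,\cdot)]=\varphi(X,\cdot)^{-2}.
\end{equation}

A semiconcave function is twice differentiable almost everywhere, by Alexandrov's theorem. Its distributional Laplacian is the sum of its pointwise Laplacian and a nonpositive singular measure, see \cite[Chapter 6]{EG}. For such functions we understand $\mathcal S[v]$ pointwise.

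\begin{lem}\label{lem:yamabe}
If $v$ is semiconcave on $\Sp^N$, then $\int_{\Sp^N}\mathcal S[v]_+^{N/2}\geq|\Sp^N|$.
\end{lem}

\begin{proof}
For $N=2$ this follows from $\int\Delta_{\Sp^2}v\geq0$. For $N\geq3$, let $w=\E^{-(N-2)v/2}$. Then
\[
\int w^2\Delta_{\Sp^N}v\geq-\int\langle D(w^2),Dv\rangle=(N-2)\int w^2|Dv|^2 ,
\]
and so
\[
\int w^2\mathcal S[v]\geq\int\Bigl(w^2+\frac4{N(N-2)}|Dw|^2\Bigr)\geq|\Sp^N|^{\frac2N}\Bigl(\int w^{\frac{2N}{N-2}}\Bigr)^{\frac{N-2}N}.
\]
The last step is the sharp Sobolev inequality on $\Sp^N$, see \cite{Au,Be}. H\"older's inequality applied to the left side completes the proof.
\end{proof}

\subsection{Algebraic inequalities}
Let $Q$ be a symmetric $n\times n$ matrix with eigenvalues $1,\dots,1,t$, where $0<t\leq1$. For a positive definite symmetric matrix $M$, define
\begin{equation}\label{eq:J}
\Theta=1-\frac2N\tr(QM^{-1}),\qquad J(M,Q)=\Theta_+^{N/2}\det M .
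\end{equation}
We set $J(M,Q)=0$ if $M$ is not positive definite.

\begin{lem}\label{lem:red}
Let $Q=\operatorname{diag}(1,\dots,1,t)$ and $M>0$. There is a positive definite matrix $M'=\operatorname{diag}(\alpha,\dots,\alpha,\beta)$ with $t\alpha\leq\beta\leq\alpha$, such that $\tr M'=\tr M$ and $J(M',Q)\geq J(M,Q)$.
\end{lem}

\begin{proof}
We have $\det M\leq\prod_iM_{ii}$ and $(M^{-1})_{ii}\geq1/M_{ii}$. So neither $\det M$ nor $\Theta$ decreases if we discard the off-diagonal entries. The same is true if we then replace the first $n-1$ diagonal entries by their mean $\alpha$. Now vary the last entry $\beta$, keeping $(n-1)\alpha+\beta$ fixed. Then
\[
\frac d{d\beta}\log\det M=\frac1\beta-\frac1\alpha,\qquad
\frac{d\Theta}{d\beta}=\frac2N\Bigl(\frac t{\beta^2}-\frac1{\alpha^2}\Bigr).
\]
Both derivatives are positive if $\beta<t\alpha$, and both are negative if $\beta>\alpha$.
\end{proof}

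\begin{lem}\label{lem:alg}
Suppose that $n\leq N\leq2n-2$, and put $c=(n-1)(2n-2-N)/N$. If $J=J(M,Q)>0$, then
\[
\tr(M-Q)\geq\sqrt{n^2J^{2/n}+c^2}.
\]
\end{lem}

\begin{proof}
We may assume that $M$ has the form given by Lemma \ref{lem:red}. Let $\gamma=2(n-1)/N\in[1,2)$, so that $c=(n-1)(\gamma-1)$. The number $\delta=1-\Theta$ satisfies
\[
1>\delta=\frac2N\Bigl(\frac{n-1}\alpha+\frac t\beta\Bigr)\geq\frac\gamma\alpha\geq\frac1\alpha\geq\frac t\beta .
\]
The function $h(x)=x^{-1}\log(1-x)$ is decreasing on $(0,1)$. Therefore
\[
\frac N2\log\Theta=\Bigl(\frac{n-1}\alpha+\frac t\beta\Bigr)h(\delta)
\leq\frac{n-1}\gamma\log\Bigl(1-\frac\gamma\alpha\Bigr)+\log\Bigl(1-\frac t\beta\Bigr).
\]
This says that $J\leq\rho^{n-1}(\beta-t)$, where $\rho=\alpha^{1-1/\gamma}(\alpha-\gamma)^{1/\gamma}$. The weighted arithmetic-geometric mean inequality gives
\begin{align*}
\rho^2&=(\alpha-\gamma)\cdot\alpha^{2-\frac2\gamma}(\alpha-\gamma)^{\frac2\gamma-1}\\
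&\leq(\alpha-\gamma)(\alpha+\gamma-2)=(\alpha-1)^2-(\gamma-1)^2 .
\end{align*}
Since $\alpha>1$ and $\beta>t$, we conclude that
\begin{align*}
\tr(M-Q)&\geq\sqrt{(n-1)^2\rho^2+c^2}+(\beta-t)\\
&\geq\sqrt{\bigl((n-1)\rho+\beta-t\bigr)^2+c^2}\geq\sqrt{n^2J^{2/n}+c^2}.\qedhere
\end{align*}
\end{proof}

The next lemma covers surfaces in codimension two.

\begin{lem}\label{lem:alg2}
Suppose that $n=2$, $N=3$, $k\geq\frac12$ and $\tr(M-Q)\leq2k$. Then
\[
J(M,Q)\leq k^2-t+\tfrac3{14}(1+t)^2 .
\]
\end{lem}

\begin{proof}
The right side is decreasing in $t\in(0,1]$, so it is at least $\frac14-\frac17=\frac3{28}$. We may thus assume $J>0$. Adding a positive multiple of the identity to $M$ increases $J$. So we may also assume that $\tr(M-Q)=2k$, and that $M$ has the form given by Lemma \ref{lem:red}.

Put $P=\alpha\beta$ and $x=\frac1\alpha+\frac t\beta<\frac32$, so that $J=P(1-\frac23x)^{3/2}$. We have
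\[
P(1-x)=(\alpha-1)(\beta-t)-t\leq k^2-t,\qquad
Px^2=\frac\beta\alpha+2t+t^2\frac\alpha\beta\leq(1+t)^2,
\]
where the last inequality uses $t\leq\beta/\alpha\leq1$. Note also that $15^{-3/2}<\frac1{50}$.

If $x\geq\frac75$, then $P\leq\frac{100}{49}$, and $J\leq15^{-3/2}P<\frac2{49}<\frac3{28}$.

Suppose that $x\leq\frac75$. The function $x^{-2}\bigl((1-\frac23x)^{3/2}-1+x\bigr)$ has a power series with positive coefficients, so it is increasing. Its value at $\frac75$ is less than $\frac{25}{49}(\frac1{50}+\frac25)=\frac3{14}$. Hence $J\leq P(1-x)+\frac3{14}Px^2$, and the claim follows.
\end{proof}

\section{The horospherical Gauss map of a function on a submanifold}
Let $u\in C^2(\Sigma)$. For an interior point $x$ with $|\nabla u(x)|<1$, let
\[
U_x=\{y\in T_x^\perp\Sigma:\ |\nabla u(x)|^2+|y|^2=1\}.
\]
This is a round sphere of dimension $m-1$. We denote its measure by $dy$, which is the counting measure when $m=1$. These spheres form a $C^1$ manifold $U$ of dimension $N$. At $(x,y)\in U$ we define
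\begin{equation}\label{eq:M}
Q=\mathrm I-\nabla u\otimes\nabla u,\qquad M=\nabla^2u-\langle\II,y\rangle+Q .
\end{equation}
The eigenvalues of $Q$ are $1,\dots,1$ and $t=|y|^2$. In this section we prove the following estimate.

\begin{prop}\label{prop:key}
Let $u\in C^2(\Sigma)$ satisfy $\partial_\eta u\geq1$ on $\partial\Sigma$. If $m=1$, assume also that the set $\{|\nabla u|=1\}$ has measure zero. Then
\begin{equation}\label{eq:key}
|\Sp^N|\leq\int_{\{|\nabla u|<1\}}\int_{U_x}J(M,Q)\,\frac{dy}{|y|}\,d\mu(x).
\end{equation}
\end{prop}

\subsection{The Gauss map}
Define the $C^1$ map $G:U\to\Sp^N$ by
\begin{equation}\label{eq:G}
\xi\bigl(X(x),G(x,y)\bigr)=\nabla u(x)+y .
\end{equation}
Thus $G(x,y)$ is the direction of the null vector $X+\nabla u+y$. On $U$ we write $\varphi$ and $\xi$ for their values at $(X(x),G(x,y))$.

\begin{lem}\label{lem:jac}
The Jacobian of $G$ with respect to the measure $dy\,d\mu$ is $\varphi^N|\det M|/|y|$.
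\end{lem}

\begin{proof}
Let $W\in T_{(x,y)}U$ project to $w\in T_x\Sigma$. Differentiating \eqref{eq:G} and using \eqref{eq:hessb}, we find
\[
\mathcal L(W):=D_{dG(W)}\xi=\bar\nabla_W(\nabla u+y)+w-\langle w,\xi\rangle\xi\ \in\ \xi^\perp .
\]
By \eqref{eq:conf}, the Jacobian of $G$ is $\varphi^N$ times that of $\mathcal L$. There is an orthogonal splitting
\[
\xi^\perp=T_yU_x\oplus\iota(T_x\Sigma),\qquad \iota(w)=w-\frac{\langle\nabla u,w\rangle}{|y|^2}\,y .
\]
The map $\iota$ multiplies volume by $(1+|\nabla u|^2/|y|^2)^{1/2}=1/|y|$. On vertical vectors $W\in T_yU_x$ the map $\mathcal L$ is the identity. For general $W$, the component of $\mathcal L(W)$ tangent to $\Sigma$ is $Mw$, so its component in $\iota(T_x\Sigma)$ is $\iota(Mw)$. Thus $\mathcal L$ is block triangular, with Jacobian $|\det M|/|y|$.
\end{proof}

\subsection{The support function}
Define
\begin{equation}\label{eq:v}
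v(\e)=\min_{x\in\Sigma}F(x,\e),\qquad F(x,\e)=u(x)+b(X(x),\e).
\end{equation}
The functions $F(x,\cdot)$ are uniformly bounded in $C^2(\Sp^N)$, so $v$ is semiconcave. When $u<0$, the set $\{b(\cdot,\e)<v(\e)\}$ is the largest open horo-ball centred at $\e$ which misses all the balls of radius $-u(x)$ about $X(x)$. The next lemma takes the place of the trace of the formula for the Schouten tensor in \cite{ACW,EGM}.

\begin{lem}\label{lem:scal}
Let $(x,y)\in U$ and $\e=G(x,y)$. Suppose that the minimum in \eqref{eq:v} is attained at $x$. Then $M\geq0$. If moreover $M>0$ and $v$ is twice differentiable at $\e$, then
\[
\mathcal S[v](\e)\leq\varphi^{-2}\Bigl(1-\frac2N\tr(QM^{-1})\Bigr).
\]
\end{lem}

\begin{proof}
By \eqref{eq:hessb} and \eqref{eq:G}, the function $F(\cdot,\e)$ has gradient zero and Hessian $M$ at $x$. This gives $M\geq0$.

Let $C=\nabla DF:T_\e\Sp^N\to T_x\Sigma$ be the mixed second derivative, so that $Cw=-(D_w\xi)^\top$. By \eqref{eq:conf}, $\varphi D\xi$ is an isometry onto $\xi^\perp$. Hence, for $w\in T_x\Sigma$,
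\[
\varphi^2|C^Tw|^2=|w|^2-\langle w,\xi\rangle^2=\langle Qw,w\rangle ,
\]
that is, $CC^T=\varphi^{-2}Q$.

For small $w\in T_\e\Sp^N$ we have
\[
v(\exp_\e w)\leq F\bigl(\exp_x(-M^{-1}Cw),\exp_\e w\bigr),
\]
with equality at $w=0$. Expanding to second order gives
\[
Dv=Db,\qquad D^2v\leq D^2b-C^TM^{-1}C ,
\]
where $b=b(X(x),\cdot)$. We take the trace and use \eqref{eq:round}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Let $\e\in\Sp^N$, and let $x$ attain the minimum in \eqref{eq:v}.

If $x\in\partial\Sigma$, then $0\geq\partial_\eta F\geq1-\langle\xi,\eta\rangle$, which forces $\xi(X(x),\e)=\eta(x)$. Such points $\e$ lie in a smooth image of $\partial\Sigma$, and so form a null set.

If $x$ is an interior point, then $\xi(X(x),\e)=\nabla u(x)+y$ for some normal vector $y$. The points $\e$ for which $y=0$ lie in the image of $\{|\nabla u|=1\}$ under the $C^1$ map which sends $x$ to the direction of $X+\nabla u/|\nabla u|$. This image is a null set, because $n<N$ if $m\geq2$, and by assumption if $m=1$.

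For all other $\e$ we have $(x,y)\in U$ and $\e=G(x,y)$. By Lemma \ref{lem:jac} and the area formula, $G(\{\det M=0\})$ is also a null set.

It follows from Lemma \ref{lem:scal} that almost every $\e$ has a preimage in $\{M>0\}\subset U$ at which $\mathcal S[v](\e)\leq\varphi^{-2}\Theta$. Lemma \ref{lem:yamabe}, the area formula and Lemma \ref{lem:jac} now give
\[
|\Sp^N|\leq\int_{\Sp^N}\mathcal S[v]_+^{N/2}
\leq\int_{\{M>0\}}\varphi^{-N}\Theta_+^{N/2}\,\frac{\varphi^N\det M}{|y|}\,dy\,d\mu .
\]
The powers of $\varphi$ cancel, and we obtain \eqref{eq:key}.
\end{proof}

\section{Proof of Theorem \ref{thm1}}
The square root of the right side of \eqref{eq:main} is a norm of $f$, and $\Lambda(f)$ is additive over components. So we may assume that $\Sigma$ is connected. Here $N=n+1\leq2n-2$, and the constant in Lemma \ref{lem:alg} is $c_n$.

Since $c_n<n-1$, the inequality \eqref{eq:linear} shows that there is $\lambda>0$ for which the function
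\[
\Phi=\sqrt{n^2\lambda^2f^{\frac{2n}{n-1}}+c_n^2f^2}
\]
satisfies $\int_\Sigma\Phi\,d\mu=\Lambda(f)$. This is the compatibility condition for the Neumann problem
\[
\dv(f\nabla u)=\Phi-\sqrt{|\nabla f|^2+f^2|H|^2}\ \text{ in }\Sigma,\qquad \partial_\eta u=1\ \text{ on }\partial\Sigma .
\]
The right side is Lipschitz, so the problem has a solution $u\in C^2(\Sigma)$.

At $(x,y)\in U$ the vector $\nabla u+y$ has unit length. Therefore
\[
f\tr(M-Q)=\dv(f\nabla u)-\langle\nabla f+fH,\nabla u+y\rangle\leq\Phi .
\]
By Lemma \ref{lem:alg}, this implies $J(M,Q)\leq\lambda^nf^{\frac n{n-1}}$ on $U$. Each $U_x$ is a circle of length $2\pi|y|$, and $|\Sp^{n+1}|=2\pi|\BB^n|$. Proposition \ref{prop:key} thus yields
\begin{equation}\label{eq:lambda}
|\BB^n|\leq\lambda^n\int_\Sigma f^{\frac n{n-1}}d\mu .
\end{equation}
On the other hand, the triangle inequality for integrals with values in $\mathbb R^2$ gives
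\[
\Lambda(f)^2=\Bigl(\int_\Sigma\Phi\,d\mu\Bigr)^2\geq n^2\lambda^2\Bigl(\int_\Sigma f^{\frac n{n-1}}d\mu\Bigr)^2+c_n^2\Bigl(\int_\Sigma f\,d\mu\Bigr)^2 .
\]
Inserting \eqref{eq:lambda} proves \eqref{eq:main}. \qed

\begin{proof}[Proof of Corollary \ref{cor1}]
The first inequality follows from \eqref{eq:main} with $f=1$. For the second, let $R$ be the radius of a ball of volume $V=|\Sigma|$ in $\HH^n$. Then
\[
V=n|\BB^n|\int_0^R\sinh^{n-1}r\,dr\geq|\BB^n|\frac{\sinh^nR}{\cosh R},
\]
and hence
\[
n^2|\BB^n|^{\frac2n}V^{\frac{2(n-1)}n}+n^2V^2\geq I_n(V)^2\,\frac{\cosh^{2/n}R+\sinh^2R}{\cosh^2R}\geq I_n(V)^2 .
\]
We combine this with \eqref{eq:main} and $n-5\leq c_n\leq n$.
\end{proof}

\section{Proof of Theorem \ref{thm2}}
Each of the two lower bounds for $L$, when divided by $A$, is decreasing in $A$. Both bounds are therefore subadditive, and we may assume that $\Sigma$ is connected.

\subsection{Surfaces in $\HH^4$}
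Let $k=L/(2A)$. By \eqref{eq:linear} we have $k\geq\frac12$. Let $u\in C^2(\Sigma)$ solve
\[
\Delta u=2k-|H|\ \text{ in }\Sigma,\qquad\partial_\eta u=1\ \text{ on }\partial\Sigma .
\]
For $0<\sigma\leq1$ we apply Proposition \ref{prop:key} to $u/\sqrt\sigma$. For this function, $\tr(M-Q)\leq2k/\sqrt\sigma$ and $t=1-|\nabla u|^2/\sigma$. Since $|\Sp^3|=2\pi^2$, Lemma \ref{lem:alg2} gives
\[
\pi\sigma\leq\int_{\{|\nabla u|^2<\sigma\}}\Bigl(k^2+\sigma\chi\Bigl(\frac{|\nabla u|^2}\sigma\Bigr)\Bigr)d\mu,
\qquad\chi(q)=\frac{3q^2+2q-2}{14}.
\]
Let $V(\sigma)=|\{|\nabla u|^2<\sigma\}|$. By Fubini's theorem the last inequality reads
\begin{equation}\label{eq:volterra}
\pi\sigma\leq\bigl(k^2+\sigma\chi(1)\bigr)V(\sigma)-\int_0^\sigma\chi'(\tau/\sigma)V(\tau)\,d\tau .
\end{equation}
Because $\int_0^1\chi=0$, the function $V_0(\sigma)=\pi\sigma/k^2$ satisfies \eqref{eq:volterra} with equality. Moreover $\chi(1)>0$ and $0<\chi'\leq\frac47$ on $[0,1]$. Subtracting, we find that $Y=(V_0-V)_+$ satisfies
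\[
k^2Y(\sigma)\leq\frac47\int_0^\sigma Y(\tau)\,d\tau .
\]
Gronwall's inequality gives $Y=0$. Hence $A\geq V(1)\geq\pi/k^2$, and $L^2=4k^2A^2\geq4\pi A$. This proves (i).

\subsection{Surfaces in $\HH^3$}
We use a nonlinear equation, which is satisfied by $u=\cosh r/\sinh R$ on a totally geodesic disc of radius $R$. We claim that there are $u\in C^2(\Sigma)$ and constants $0<\theta\leq1\leq k$, at least one of which equals $1$, such that
\begin{equation}\label{eq:nonlin}
\Delta u=2\theta z-|H|,\qquad\partial_\eta u=1,\qquad z:=\sqrt{k^2+\min\{|\nabla u|^2,1\}} .
\end{equation}

To see this, for $w\in C^1(\Sigma)$ and $a>0$ put
\[
\Gamma(a,w)=2\min\{a,1\}\sqrt{\max\{a,1\}^2+\min\{|\nabla w|^2,1\}} .
\]
This is continuous and strictly increasing in $a$, tends to zero as $a\to0$, and is at least $2a$. So there is a unique $a(w)\in(0,L/(2A)]$ with $\int_\Sigma\Gamma(a(w),w)\,d\mu=L$, and it depends continuously on $w$. Let $Tw$ be the solution with mean zero of the Neumann problem with right side $\Gamma(a(w),w)-|H|$ and conormal derivative $1$. These right sides are uniformly bounded. By the $W^{2,p}$ estimates, $T$ is a continuous map of $C^1(\Sigma)$ into itself with precompact image. Schauder's theorem provides a fixed point $u$, which is $C^2$ by elliptic regularity. This proves the claim, with $\theta=\min\{a(u),1\}$ and $k=\max\{a(u),1\}$. Note that $L=2\theta\int_\Sigma z\,d\mu$.

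Write $p=|\nabla u|$. Proposition \ref{prop:key} applies to $u/s$ for all but countably many $s\in(0,1)$. Here $n=N=2$, $t=1-p^2/s^2$ and $\tr(M-Q)\leq2\theta z/s$. Where $J>0$ we have $\tr(QM^{-1})<1$, so that $M>Q$ and
\[
s^2J=s^2\bigl(\det(M-Q)-\det Q\bigr)\leq\theta^2z^2-(s^2-p^2)\leq\theta^2\bigl(z^2-(s^2-p^2)\bigr).
\]
The last expression is nonnegative because $z\geq1$, so it bounds $s^2J$ everywhere. Each $U_x$ consists of two points, and \eqref{eq:key} gives
\[
2\pi s\leq\theta^2\int_{\{p<s\}}\frac{z^2-(s^2-p^2)}{\sqrt{s^2-p^2}}\,d\mu .
\]
For $0<r\leq1$, we multiply by $s(r^2-s^2)^{-1/2}$ and integrate over $0<s<r$. Since
\[
\int_p^r\frac{s\,ds}{\sqrt{(s^2-p^2)(r^2-s^2)}}=\frac\pi2,\qquad
\int_p^r\frac{s\sqrt{s^2-p^2}}{\sqrt{r^2-s^2}}\,ds=\frac\pi4(r^2-p^2),
\]
the result, in terms of $\zeta=\sqrt{k^2+r^2}$ and $Z=\sqrt{k^2+1}$, is
\begin{equation}\label{eq:abel}
2\pi(\zeta^2-k^2)\leq\theta^2\int_{\{z<\zeta\}}(3z^2-\zeta^2)\,d\mu,\qquad k<\zeta\leq Z .
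\end{equation}

We apply to both sides of \eqref{eq:abel} the positive functionals
\[
\psi\longmapsto Z^{-j}\psi(Z)+j\int_k^Z\psi(\zeta)\zeta^{-j-1}d\zeta,\qquad j=1,3 .
\]
On $\zeta^2-k^2$ they take the values $2(Z-k)$ and $2(k^{-1}-Z^{-1})$. On $(3z^2-\zeta^2)\mathbf 1_{\{\zeta>z\}}$, with $z<Z$, they take the values $2(2z-Z)$ and $2/Z$. The last two expressions are positive at $z=Z$, so we may extend the integrals to all of $\Sigma$. We obtain
\begin{equation}\label{eq:two}
\theta L\geq Z\theta^2A+2\pi(Z-k),\qquad\theta^2A\geq2\pi\Bigl(\frac Zk-1\Bigr).
\end{equation}

If $\theta=1$, the first inequality and $Z^2-k^2=1$ give
\[
L\geq Z(A+2\pi)-2\pi k\geq\sqrt{(A+2\pi)^2-4\pi^2}=\sqrt{4\pi A+A^2}.
\]
If $k=1$, then $Z=\sqrt2$, and the second inequality says that $\tau=\theta\sqrt{A/A_*}\geq1$. The first then gives
\[
L\geq\bigl(\sqrt2\,\tau+\tau^{-1}\bigr)\sqrt{A_*A}\geq(\sqrt2+1)\sqrt{A_*A}=\sqrt{4\pi A+A_*A}.
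\]
In either case (ii) follows. \qed

\section{Proof of Theorem \ref{thm3}}
\subsection{The logarithmic Sobolev inequality}
Let $u\in C^2(\Sigma)$. As $\partial\Sigma$ is empty, Proposition \ref{prop:key} applies to $u/s$ for almost every $s>0$. Since $N\leq2n-2$, Lemma \ref{lem:alg} gives $J\leq(\tr(M-Q)/n)_+^n$. After rescaling $y$ by the factor $s$, we obtain
\[
|\Sp^N|s^N\leq\int_{\{|\nabla u|<s\}}\int_{\{|y|^2=s^2-|\nabla u|^2\}}\Bigl(\frac{\Delta u-\langle H,y\rangle}n\Bigr)_+^n\frac s{|y|}\,dy\,d\mu .
\]
We multiply by $\E^{-s^2/4}$ and integrate in $s$, using $s\,ds=|y|\,d|y|$ and the inequality $(a/n)_+^n\leq\E^{a-n}$. This gives
\begin{equation}\label{eq:gauss}
(4\pi)^{\frac{n+m}2}\leq\int_\Sigma\int_{T_x^\perp\Sigma}\exp\Bigl(\Delta u-\langle H,y\rangle-n-\frac{|\nabla u|^2+|y|^2}4\Bigr)dy\,d\mu ,
\end{equation}
where $dy$ is now Lebesgue measure on the normal space.

The rest of the argument follows \cite{Br2}. Choose the constant $a$ so that the equation
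\[
\dv(f\nabla u)=f\log f+af-\frac{|\nabla f|^2}f-f|H|^2
\]
is solvable, that is, so that its right side has integral zero. For a solution $u$, the exponent in \eqref{eq:gauss} equals
\[
\log f+a-n-\tfrac14|\nabla u+2\nabla\log f|^2-\tfrac14|y+2H|^2 .
\]
Hence $(4\pi)^{(n+m)/2}\leq\E^{a-n}(4\pi)^{m/2}$. Thus $a\geq n+\frac n2\log(4\pi)$, which is (i).

\subsection{The Willmore type inequality}
We take $m=1$ and $u=0$ in Proposition \ref{prop:key}. Then $N=n$, $Q=\mathrm I$, and $U_x$ consists of the two unit normals. If $M>0$, the mean of its eigenvalues is $\alpha=1-\langle H,y\rangle/n$. We have $\det M\leq\alpha^n$ and $\tr M^{-1}\geq n/\alpha$, so
\[
J\leq\alpha^n\Bigl(1-\frac2\alpha\Bigr)_+^{n/2}.
\]
Thus $J$ vanishes unless $\langle H,y\rangle<-n$. At each point this happens for at most one of the two normals, and in that case $\alpha(\alpha-2)=|H|^2/n^2-1$. Now (ii) follows from \eqref{eq:key}. \qed

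\end{document}
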